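\documentclass[12pt]{amsart}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bC}{\mathbb C}
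\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\IV}{\mathrm{IV}}

\title{Mirror partners of Kodaira fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct mirror partners for Kodaira fibers of additive type.
Let $F$ be a reducible fiber of a rational elliptic surface with a section and a nodal fiber.
We prove that $D^b(F)$ is a direct summand of the derived Fukaya category of the del Pezzo surface of degree one, taken relative to a smooth anticanonical curve and twisted by a B-field.
This covers the types $\III$, $\IV$, $\I_0^*,\dots,\I_4^*$, $\IV^*$, $\III^*$ and $\II^*$, with their non-reduced structures.
Under the equivalence, half-spherical twists act on Lagrangians as Dehn twists along Lagrangian spheres.
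We also obtain mirrors for the cuspidal cubic and for fibers of types $\I_n^*$ and ${}_m\I_n$ with $n\geq 1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The singular fibers of relatively minimal elliptic surfaces, called \emph{Kodaira fibers}, are the basic examples of singular Calabi--Yau curves.
Homological mirror symmetry is well understood for those of type $\I_n$.
Lekili--Perutz \cite{LPe} and Lekili--Polishchuk \cite{LPo} showed that the mirror is the torus with $n$ punctures, and Opper \cite{Opp} related the autoequivalence group to its mapping class group.

Arai \cite{Ara} used this to study autoequivalences of elliptic surfaces.
Let $i\colon F\hookrightarrow Y$ be a reducible fiber and $G$ a component of $F$.
He showed that the spherical twist $T_{\cO_G(a)}$ of $D^b(Y)$ restricts to an autoequivalence $H_{\cO_G(a)}$ of $D^b(F)$, the \emph{half-spherical twist}, which satisfies
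\begin{equation}\label{eq:half}
 i_*\circ H_{\cO_G(a)}\cong T_{\cO_G(a)}\circ i_* .
\end{equation}
For type $\I_n$ he identified it with a half twist of the punctured torus.
Half-spherical twists exist on every reducible fiber, but he points out that for the other types there is no candidate for a mirror \cite[Section 5.2]{Ara}.

The remaining non-multiple fibers are called \emph{additive}.
Most of them are non-reduced.
The reduced ones, of types $\II$, $\III$ and $\IV$, do occur in \cite{LPe,LPo}.
However, they correspond to the trivial $A_\infty$-structure on the Floer cohomology algebra of a punctured torus, which is not the structure given by Floer theory.

\subsection{The del Pezzo surface of degree one}
We find the mirrors of additive fibers in real dimension four.
Let $X$ be a del Pezzo surface of degree one with a monotone K\"ahler form, $D\subset X$ a smooth anticanonical curve, and $b$ a B-field on $X$.
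The \emph{relative Fukaya category} $\cF(X,D,b)$ has as objects closed exact Lagrangian branes in $U=X\setminus D$.
It counts holomorphic polygons $u$ in $X$ with the factor $q^{u\cdot D}$, where $q$ is a variable of degree two.
In particular it is $\bZ$-graded, and we regard it as a category over $\bC$.
A \emph{block} is a full subcategory which is orthogonal on both sides to all the remaining branes.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Let $Y$ be a rational elliptic surface with a section and a fiber of type $\I_1$, and let $F$ be a reducible fiber of $Y$.
Then there exist a B-field $b$ on $X$, a block $\cF_F\subset\cF(X,D,b)$, and an equivalence
\[
 \Psi_F\colon D^b\cF_F\xrightarrow{\ \sim\ }D^b(F).
\]
For every component $G\subset F$ and $a\in\bZ$, the sheaf $\cO_G(a)$ corresponds to a Lagrangian sphere $L_{G,a}$.
If $F$ is of type $\II^*$, one can take $b=0$.
\end{theorem}

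The types $\III$, $\IV$, $\I_0^*,\dots,\I_4^*$, $\IV^*$, $\III^*$ and $\II^*$ all occur on such surfaces \cite{Per}.
Thus one symplectic pair serves for all of them, and only the B-field changes.
Our second result is the counterpart of Arai's theorem on half twists.

\begin{theorem}[Theorem \ref{thm:twist}]\label{thm:B}
Let $\tau_{G,a}$ be the Dehn twist along $L_{G,a}$.
For every brane $L$ in $\cF_F$ we have
\[
 \Psi_F(\tau_{G,a}L)\cong H_{\cO_G(a)}(\Psi_F(L)).
\]
\end{theorem}

The closest earlier result is due to Hacking and Keating \cite{HK}; see also \cite{Var}.
They showed that $U$, with no B-field, is mirror to the complement of a nodal fiber in a particular rational elliptic surface.
They also explain that B-fields should correspond to deformations of that surface.
Section \ref{sec:exact} follows their method.
On the other hand, the $\bZ/2$-graded Fukaya category of a closed Fano variety is expected to recover the singularity categories of the fibers of its mirror.
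Sheridan \cite{She} proved this for Fano hypersurfaces.
Theorem \ref{thm:A} recovers the whole derived category of the fiber.

The use of a degree two variable to pass to a hypersurface goes back to Eisenbud \cite{Eis}, Isik \cite{Isi} and Shipman \cite{Shi}.
It appears together with relative Fukaya categories in the work of Lekili and Segal \cite{LS}.
Lekili \cite{Lek} has studied the opposite direction, in which a Kodaira fiber is a Lagrangian skeleton.

The proof of Theorem \ref{thm:A} has three steps.
\begin{enumerate}
\item[(A)] At $q=0$, the block generates the category $D^b_F(Y)$ of complexes on $Y$ supported on $F$.
We prove this by realizing each $\cO_G(a)$ as a matching sphere.
\item[(B)] A deformation of this category with a parameter of degree two is governed by one power series $\beta\in\bC[[t]]$, where $t$ is an equation of $F$.
The deformed category embeds into the derived category of the zero locus of $\beta$.
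\item[(C)] The series $\beta$ has a simple zero.
\end{enumerate}
Step (C) requires no count of holomorphic discs.
Moving $D$ around in its pencil produces Lagrangian spheres which are Hamiltonian isotopic in $X$ but not homologous in $U$.
The order of $\beta$ must divide the differences of their classes, and the Picard--Lefschetz formula shows that these have no common divisor.

\subsection{The remaining fibers}
The cuspidal cubic is obtained from a fiber of type $\III$ by a contraction.
The fibers $\I_n^*$ with $n\geq5$ do not lie on rational elliptic surfaces.
For these, and for multiple fibers, we use quotients of a two-dimensional torus.

\begin{theorem}[Proposition \ref{prop:cusp} and Theorem \ref{thm:torus}]\label{thm:C}
\leavevmode
\begin{enumerate}
\item The derived category of the cuspidal cubic is the quotient of $D^b\cF_F$ by one Lagrangian sphere, where $F$ is of type $\III$.
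\item For $n\geq1$, the category of perfect complexes on a fiber of type $\I_n^*$ is the split-closed derived Fukaya category of the orbifold $(\mathbb R^2/\bZ^2)/\pm1$ relative to $n$ points, truncated at first order.
The same construction for a translation of order $m$ gives a fiber of type ${}_m\I_n$.
\end{enumerate}
\end{theorem}

Every additive type therefore has a mirror.
Three things are not proved here.
We do not treat multiples of smooth fibers.
Theorem \ref{thm:B} is a statement about objects, not an isomorphism of functors.
Finally, the type of a non-reduced fiber need not determine its scheme structure.
Proposition \ref{prop:coverage} shows that our results reach every additive fiber, except those of type $\II^*$ at which the $j$-invariant vanishes to order greater than two.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the results on Fukaya categories and Koszul duality that we use.
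Step (A) is carried out in Section \ref{sec:exact}.
Steps (B) and (C), and Theorems \ref{thm:A} and \ref{thm:B}, are proved in Section \ref{sec:deformation}.
Section \ref{sec:others} deals with the remaining fibers.

\subsection{Notations and conventions}
\begin{enumerate}
\item We work over $\bC$. Elliptic surfaces are relatively minimal, fibers are scheme-theoretic, and their components carry the reduced structure.
\item $D^b(Z)$ is the bounded derived category of coherent sheaves on $Z$, and $\Perf(Z)$ is the category of perfect complexes. Both carry their standard dg enhancements. Functors between them are derived.
\item For an $A_\infty$-category $\cA$, we write $D^b\cA$ for its triangulated envelope and $D^\pi\cA$ for the idempotent completion of $D^b\cA$.
\item Homology groups have integer coefficients.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Relative Fukaya categories}
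We choose $X$ so that its anticanonical pencil has twelve nodal members.
Let $s_D$ be an equation of a smooth member $D$.
Fix a metric of positive curvature on $-K_X$, and give $X$ the resulting K\"ahler form in the class $c_1(X)$.
Then $U=X\setminus D$ is an exact symplectic manifold, graded by the holomorphic volume form $1/s_D$.

A \emph{B-field} is a closed complex $2$-form $b$.
Its \emph{period character} is $\per_b(x)=\exp\int_x b$, defined on second homology.
A \emph{brane} is a closed connected exact Lagrangian $L\subset U$ with a grading, a spin structure, and a complex line bundle with connection.
We require the curvature to cancel $b|_L$, so that the weight
\begin{equation}\label{eq:weight}
 \exp\Bigl(\int u^*b\Bigr)\cdot\mathrm{hol}(\partial u)
\end{equation}
of a polygon $u$ depends only on its homotopy class; see \cite{AKO,ACLL}.
A Lagrangian sphere $L$ underlies a brane if and only if $\per_b[L]=1$, and this brane is unique up to shift.

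Counting polygons in $U$ with these weights defines the exact Fukaya category $\cF(U,b)$.
It depends only on the period character on $H_2(U)$.
Indeed, two B-fields with the same character differ by the curvature of a line bundle, with which we can tensor all branes.

Now suppose that $b$ is defined on $X$.
A disc $u$ with boundary on a brane has area $u\cdot D$ and Maslov index $2u\cdot D$, so branes are monotone in $X$.
Let $w(L)\in\bC$ be the weighted number of Maslov index two discs through a general point of $L$.

We use the construction of the monotone Fukaya category in \cite[Section 2]{She}.
Near $D$, we take the Hamiltonian terms to vanish and the almost complex structures to be the integrable one.
This does not obstruct transversality, because a small neighborhood of the torus $D$ contains no nonconstant holomorphic sphere.
By positivity of intersections, every polygon satisfies $u\cdot D\geq0$, with equality only if it lies in $U$.
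Multiplying \eqref{eq:weight} by $q^{u\cdot D}$, with $\deg q=2$, gives $\bZ$-graded operations $\mu^k$ on Floer complexes which are finite and free over $\bC[q]$; compare \cite{Sei02} and \cite[Section 3]{She}.
They have the following standard properties.
\begin{enumerate}
\item[(F1)] On the Floer complex of $L$ and $L'$ one has $\mu^1\mu^1=q\,(w(L)-w(L'))$.
The branes with a fixed value of $w$ form an $A_\infty$-category without curvature.
We define $\cF(X,D,b)$ as the disjoint union of these categories.
\item[(F2)] Setting $q=0$ gives the operations of $\cF(U,b)$.
\item[(F3)] Setting $q=1$ gives the operations of the $\bZ/2$-graded monotone Fukaya category of $X$.
Hence two sphere branes which are Hamiltonian isotopic in $X$, compatibly with the orientations given by their gradings, have the same $w$ and become isomorphic after inverting $q$.
\end{enumerate}

\begin{lemma}\label{lem:potential}
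Let $L,L'$ be branes.
If their Floer cohomology in $U$ is nonzero, then $w(L)=w(L')$.
If it is zero, then they are orthogonal in $\cF(X,D,b)$.
\end{lemma}

\begin{proof}
The coefficient of $q$ in (F1) shows that the scalar $w(L)-w(L')$ is null-homotopic on the Floer complex in $U$.
This gives the first claim.
The second holds because a finite free dg $\bC[q]$-module which is acyclic modulo $q$ is acyclic.
\end{proof}

\subsection{Lefschetz thimbles}
Let $D'$ be a second smooth anticanonical curve.
The function $p=s_{D'}/s_D\colon U\to\bC$ is a Lefschetz fibration with twelve critical points.
Its fiber $\Sigma=p^{-1}(0)$ is a once-punctured torus, graded by a holomorphic $1$-form on $D'$.
We treat $p$ as an exact Lefschetz fibration as in \cite[Section 19]{Sei08}.
We do not distinguish $U$ from its completion, since the Liouville flow moves closed exact Lagrangians from the latter into the former.

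Let $b$ be a B-field on $U$ with $b|_\Sigma=0$.
A Lefschetz thimble is a disc, so it carries a unique line bundle with connection of the required curvature.
This restricts to a rank one local system on the vanishing cycle.

\begin{theorem}[Seidel {\cite[Sections 17 and 18]{Sei08}}]\label{thm:seidel}
There is a triangulated $A_\infty$-category $D^b\cF(p,b)$ with the following properties.
\begin{enumerate}
\item For any distinguished basis of vanishing paths, the graded thimbles form a full exceptional collection.
Their endomorphism algebra is the directed subcategory of $\cF(\Sigma)$ formed by the vanishing cycles with their local systems.
\item Hurwitz moves of the basis correspond to mutations of the collection.
\item $\cF(U,b)$ is a full subcategory.
Morphisms between a closed brane and a thimble are given by Floer cohomology.
By Poincar\'e duality, the Serre functor sends a closed brane $L$ to $L[2]$.
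\item For a sphere brane $L$ and a closed brane $L'$, the Dehn twist $\tau_LL'$ is isomorphic to the spherical twist $T_LL'$.
\end{enumerate}
\end{theorem}

\begin{remark}
The book \cite{Sei08} is written with trivial weights, and its proofs apply with the weights \eqref{eq:weight}.
The moduli spaces are unchanged.
The weights are locally constant on them and multiplicative under gluing, so identities obtained from cobordisms persist.
The explicit count behind (4) is local near the sphere, where $b$ can be removed by tensoring with a line bundle.
This also defines the action of $\tau_L$ on branes.
Generation and mutation are deduced from (4) in a double branched cover of $U$, to which $b$ and the line bundles pull back equivariantly.
\end{remark}

The thimbles form a basis of both $K_0(D^b\cF(p,b))$ and $H_2(U,\Sigma)$, and we identify these groups.
Euler characteristics of Floer cohomology are intersection numbers, and the Euler form is nondegenerate.
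Hence the class of a closed brane is its homology class, which lies in
\begin{equation}\label{eq:H2}
 H_2(U)=\ker\bigl(\partial\colon H_2(U,\Sigma)\to H_1(\Sigma)\bigr).
\end{equation}
On $H_2(U)$, the Euler form is minus the intersection form.

We need two facts about the fiber.

\begin{theorem}[{\cite{LPe}}; see also \cite{LPo,HK}]\label{thm:nodal}
Let $C$ be the nodal cubic.
There is an equivalence of enhanced categories $D^\pi\cF(\Sigma)\cong\Perf(C)$.
Line bundles and structure sheaves of smooth points correspond to nonseparating exact simple closed curves with rank one local systems.
The homology class of the curve is given by the rank and the degree.
\end{theorem}

\begin{theorem}[Moishezon--Livn\'e {\cite[Part II]{Moi}}]\label{thm:moishezon}
Any two factorizations of the identity of $\mathrm{SL}(2,\bZ)$ into twelve positive Dehn twists are related by Hurwitz moves.
\end{theorem}

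Recall also that two homologous nonseparating simple closed curves on $\Sigma$ are isotopic.
If both are exact, they are Hamiltonian isotopic.

\subsection{Higher homotopies}\label{subsec:koszul}
Let $F$ be a fiber of an elliptic surface $Y\to\bP^1$ and $t$ a coordinate vanishing at its image.
Put $R=\bC[[t]]$ and $S=Y\times_{\bP^1}\Spec R$.
Let $\cD$ be the dg category of bounded below complexes of injective quasi-coherent sheaves on $S$ whose cohomology is bounded, coherent and supported on $F$.
It is an $R$-linear enhancement of $D^b_F(Y)$.

\begin{definition}
Let $\beta\in R$.
An object of the dg category $\cD_\beta$ is a complex $(E,d)\in\cD$ together with a series $\eta=\sum_{j\geq1}q^j\eta_j$, where $\eta_j$ is an endomorphism of $E$ of degree $1-2j$, such that
\[
 (d+\eta)^2=q\beta .
\]
A morphism of degree $k$ is an element of $\prod_{j\geq0}q^j\cD^{k-2j}(E,E')$.
The differential is the commutator with $d+\eta$.
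\end{definition}

Let $K_\beta=[\cO_S\xrightarrow{\beta}\cO_S]$ be the Koszul dg algebra, placed in degrees $-1$ and $0$.
The following form of Koszul duality is well known \cite{Eis,Bur,Isi,Shi}.

\begin{lemma}\label{lem:koszul}
There is a fully faithful exact functor $H^0(\cD_\beta)\to D(K_\beta)$.
It sends $(E,\eta)$ to a module whose underlying complex is quasi-isomorphic to $E$.
The cone of $q$ on this module is a shift of $K_\beta\otimes E$.
\end{lemma}

\begin{proof}
The reduced bar construction of $K_\beta$ over $\cO_S$ is the curved coalgebra $Q=\bigoplus_{j\geq0}\cO_Sq^{-j}$ dual to $(\cO_S[q],q\beta)$.
So the objects and morphisms of $\cD_\beta$ are those of strictly unital $A_\infty$-modules over $K_\beta$.
We send $(E,\eta)$ to its bar resolution $K_\beta\otimes Q\otimes E$.
This dg module is filtered by modules induced from $\cO_S$.
Over $\cO_S$ it is homotopy equivalent to the complex of injectives $E$.
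Therefore the morphism complexes of $\cD_\beta$ compute morphisms in $D(K_\beta)$.
Finally, $q$ acts surjectively on the bar resolution, with kernel $K_\beta\otimes E$.
\end{proof}

\section{The complement of the anticanonical curve}\label{sec:exact}

In this section and the next, $Y$ is a rational elliptic surface with a section, $C$ is a fiber of type $\I_1$, and $F$ is a reducible fiber.
The class of a fiber is $-K_Y$.

\subsection{Exceptional collections}
A \emph{marking} of $Y$ is a sequence of point blow-ups $Y=Y_9\to\dots\to Y_0=\bP^2$.
Let $h$ be the pullback of a line and $e_k$ the total transform of the $k$-th exceptional curve.
By \cite{Orl}, a marking gives the full exceptional collection
\begin{equation}\label{eq:collection}
 \bE=\bigl(\cO(-h),\cO,\cO(h),\cO_{e_1},\dots,\cO_{e_9}\bigr).
\end{equation}
It also gives the basis
\[
 \alpha_0=h-e_1-e_2-e_3,\qquad \alpha_k=e_k-e_{k+1}\quad(1\leq k\leq8)
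\]
of $K_Y^\perp$.
We fix one marking, and let $\mathfrak M$ be the set of collections obtained from its collection $\bE$ by mutations and shifts.

Mutate $\cO_{e_1},\cO_{e_2},\cO_{e_3}$ to the left of $\cO(h)$.
Then mutate $\cO(-h)$ to the right through the next five objects, which tensors it with $-K_{Y_3}$.
Up to shifts, the result is
\begin{equation}\label{eq:collection2}
 \bigl(\cO,\cO(h-e_1),\cO(h-e_2),\cO(h-e_3),\cO(h),\cO(h+\alpha_0),\cO_{e_4},\dots,\cO_{e_9}\bigr).
\end{equation}

\begin{lemma}\label{lem:orbit}
\leavevmode
\begin{enumerate}
\item The set $\mathfrak M$ is preserved by tensoring with line bundles.
\item If $\alpha_k$ is not effective, the reflection in $\alpha_k$ takes a marking to a marking, and their collections differ by mutations and shifts.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We prove the analogous statement on $Y_k$ by induction on $k$.
Mutating the last member of a full exceptional collection through all the others applies the Serre functor to it.
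This settles the case of $\bP^2$, and shows that tensoring with $K_{Y_k}$ preserves the mutation class.
Tensoring with a line bundle from $Y_{k-1}$ fixes $\cO_{e_k}$, so it preserves the mutation class by induction.
These line bundles and $K_{Y_k}$ generate $\Pic Y_k$.

(2) If $k\geq1$, the two blow-ups can be performed in either order.
The collections differ by exchanging two sheaves with disjoint supports, which is a mutation.
If $k=0$, the first three points are not collinear, and the quadratic transformation based at them gives the reflected marking \cite{Har}.
The reflection fixes $h-e_1$, $h-e_2$ and $h-e_3$, and exchanges $h$ with $h+\alpha_0$.
So the collections \eqref{eq:collection2} of the two markings differ by exchanging two neighbors.
Both orders are exceptional, so these neighbors are orthogonal and the exchange is a mutation.
\end{proof}

\begin{proposition}\label{prop:cone}
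Let $G$ be a component of $F$ and $a\in\bZ$.
Some collection in $\mathfrak M$ has two consecutive members $E,E'$ which are sheaves and admit a morphism $E\to E'$ whose cone is a shift of $\cO_G(a)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:orbit}(1) we may assume $a=-1$, because $G$ is a primitive class in the unimodular lattice $\Pic Y$.

The coefficients of $\alpha_0,\dots,\alpha_8$ in a class of $K_Y^\perp$ are its intersection numbers with
\[
 h,\qquad h-e_1,\qquad 2h-e_1-e_2,\qquad 3h-e_1-\dots-e_k\quad(3\leq k\leq 8).
\]
These classes are nef.
The first three are base point free.
Each of the others is pulled back from the image of $C$ in $Y_k$, an irreducible curve of positive square.
Hence effective classes in $K_Y^\perp$ have nonnegative coefficients.

Among the markings whose collection lies in $\mathfrak M$, choose one for which the sum of the coefficients of $G$ is least.
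Since $G^2<0$, there is $k$ with $G\cdot\alpha_k<0$.
If $\alpha_k$ were not effective, Lemma \ref{lem:orbit}(2) would give a marking with a smaller sum.
So $\alpha_k$ is effective.
Then $\alpha_k-G$ is effective as well, and comparing coefficients gives $G=\alpha_k$.

If $k\geq1$, the surjection $\cO_{e_k}\to\cO_{e_{k+1}}$ in \eqref{eq:collection} has kernel $\cO_G(-1)$.
If $k=0$, the injection $\cO(h)\to\cO(h+\alpha_0)$ in \eqref{eq:collection2} has cokernel $\cO_G(-1)$.
\end{proof}

\subsection{Lagrangian spheres}
We first adapt the construction of \cite{HK} to our surface $Y$.

\begin{proposition}\label{prop:FS}
There are a B-field $b$ on $U$ and an equivalence of enhanced categories
\[
 \Psi\colon D^b\cF(p,b)\xrightarrow{\ \sim\ }D^b(Y)
\]
such that every collection in $\mathfrak M$ is the image of a distinguished basis of graded thimbles.
It identifies $H_2(U)$ with
\begin{equation}\label{eq:lattice}
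 \{v\in K_0(Y)\mid \rk v=0,\ c_1(v)\cdot C=0\}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\bE=(E_1,\dots,E_{12})$.
For $j<k$, Serre duality gives $\Ext^*(E_j,E_k(-C))=0$.
Hence restriction identifies the endomorphism algebra of $\bE$ with the directed subcategory of $\Perf(C)$ on the objects $E_k|_C$.

These objects are three line bundles and nine smooth points.
Their ranks and degrees are $(1,-3)$, $(1,0)$, $(1,3)$, and nine times $(0,1)$.
The twist along an object of class $v$ acts by $T_v(x)=x-\chi(v,x)v$, where $\chi((r,d),(r',d'))=rd'-r'd$.
Applying $T_{(0,1)}^9$, $T_{(1,3)}$, $T_{(1,0)}$ and $T_{(1,-3)}$ in turn gives
\begin{align*}
 (1,0)&\mapsto(1,9)\mapsto(-5,-9)\mapsto(4,-9)\mapsto(1,0),\\
 (0,1)&\mapsto(0,1)\mapsto(-1,-2)\mapsto(1,-2)\mapsto(0,1).
\end{align*}
So the curves corresponding to the $E_k|_C$ by Theorem \ref{thm:nodal} give a factorization of the identity into twelve positive Dehn twists.
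The vanishing cycles of $p$ give another one, since $D$ is smooth.
By Theorem \ref{thm:moishezon}, some distinguished basis of thimbles $\Delta_k$ has vanishing cycles homologous to these curves, and hence Hamiltonian isotopic to them.

Choose gradings and local systems on the vanishing cycles so that they correspond to the $E_k|_C$.
As the $\Delta_k$ form a basis of $H_2(U,\Sigma)$, there is a B-field vanishing on $\Sigma$ which induces these local systems.
Theorem \ref{thm:seidel}(1) now gives $\Psi$, with $\Psi(\Delta_k)\cong E_k$, and Theorem \ref{thm:seidel}(2) gives the claim about $\mathfrak M$.

The map $\partial$ of \eqref{eq:H2} agrees on this basis with $v\mapsto(\rk v,c_1(v)\cdot C)$.
This proves the last claim.
\end{proof}

\begin{proposition}\label{prop:spheres}
For every component $G\subset F$ and $a\in\bZ$, there is a sphere brane $L_{G,a}$ with $\Psi(L_{G,a})\cong\cO_G(a)$.
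\end{proposition}

\begin{proof}
Let $E,E'$ be as in Proposition \ref{prop:cone}, and let $\Delta,\Delta'$ be the corresponding consecutive thimbles.
The class $[E']-[E]$ lies in \eqref{eq:lattice}.
So the two vanishing cycles are homologous, and hence Hamiltonian isotopic.
The two vanishing paths therefore combine to a matching path, which defines a Lagrangian sphere $L$ \cite[Section 16]{Sei08}.

The Floer cohomology of the two vanishing cycles is $\Ext^*(E,E')$, which is nonzero.
Thus their local systems agree, and $\per_b[L]=1$.
Moreover $\Ext^*(E,E')$ is a shift of $H^*(S^1)$.
As $E$ and $E'$ are sheaves with $\Hom(E,E')\neq0$, it equals $\bC\oplus\bC[-1]$.

The sphere $L$ is disjoint from the other thimbles of the basis, and meets each of $\Delta$ and $\Delta'$ transversally in one point.
Hence $\Psi(L)$ is, up to shift, the cone of a morphism $E\to E'[k]$.
This morphism is nonzero because $\Psi(L)$ is indecomposable, so $k=0$ or $k=1$.
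If $k=1$, the class of $L$ is $\pm([E]+[E'])$, whose image under $\partial$ is twice a vanishing cycle.
This contradicts \eqref{eq:H2}.
So $k=0$, and a shift of $L$ has the required image.
\end{proof}

\begin{corollary}\label{cor:extend}
There is a B-field on $X$ with the same period character on $H_2(U)$ as $b$.
If $F$ is of type $\II^*$, this character is trivial.
\end{corollary}

\begin{proof}
The kernel of $H_2(U)\to H_2(X)$ lies in the radical of the intersection form.
By \eqref{eq:lattice}, this radical is spanned by the class of a point and by $[\cO_F]$.
Both lie in the span of the classes $[\cO_G(a)]$, on which $\per_b$ is trivial by Proposition \ref{prop:spheres}.
So $\per_b$ descends to a subgroup of $H_2(X)$, and it extends to $H_2(X)$ because $\bC^*$ is divisible.
For type $\II^*$, the components span $K_Y^\perp$, so the classes $[\cO_G(a)]$ span all of \eqref{eq:lattice}.
\end{proof}

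From now on $b$ denotes a B-field on $X$ as in Corollary \ref{cor:extend}, with $b=0$ for type $\II^*$.

\begin{definition}
Let $\cF_F\subset\cF(X,D,b)$ be the full subcategory of branes $L$ such that $\Psi(L)$ is supported on $F$.
Let $\cA\subset\cF(U,b)$ be the full subcategory with the same objects.
\end{definition}

\begin{proposition}\label{prop:block}
The category $\cF_F$ is a block, the function $w$ is constant on it, and its reduction modulo $q$ is $\cA$.
The functor $\Psi$ induces an equivalence $D^b\cA\cong D^b_F(Y)$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:seidel}(3), the image of any brane is invariant under tensoring with $K_Y$, which is the pullback of $\cO_{\bP^1}(-1)$.
It is therefore supported on finitely many fibers.
Being indecomposable, it is supported on one fiber.
So $\cF_F$ is a block by Lemma \ref{lem:potential}.

A coherent sheaf supported on $F$ has a finite filtration whose quotients are sheaves on single components.
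Hence the $\cO_G(a)$ generate $D^b_F(Y)$ as a triangulated category, which proves the last claim.
In particular, every brane of $\cA$ has nonzero Floer cohomology with some $L_{G,a}$.
Since $F$ is connected, any two of these spheres are joined by a chain of them with nonzero successive Floer cohomology.
So $w$ is constant by Lemma \ref{lem:potential}, and (F2) gives the reduction modulo $q$.
\end{proof}

\section{Deformations of degree two}\label{sec:deformation}

We now determine the deformation $\cF_F$ of $\cA$.
We use the notation of Section \ref{subsec:koszul}, with $t=\infty$ on $C$, and regard $\Psi$ as an $A_\infty$-functor $\cA\to\cD$.

\subsection{The deformation class}

\begin{lemma}\label{lem:HH}
The Hochschild cohomology $HH^k(\cD)$ over $\bC$ vanishes for $k<0$, and the natural map $R\to HH^0(\cD)$ is bijective.
\end{lemma}

\begin{proof}
Put $V=Y\setminus C$.
By \cite{Toe}, $HH^*(\cD)$ consists of the derived endomorphisms of the identity functor of the category of quasi-coherent complexes on $V$ supported on $F$.
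Continuous endofunctors of this category are given by kernels supported on $F\times F$.
The kernel of the identity is the local cohomology of $\cO_\Delta$ along $F\times F$, which is the homotopy colimit of the complexes $[\cO_\Delta\xrightarrow{t^n}\cO_\Delta]$ in degrees $0$ and $1$.
Its endomorphisms are its morphisms to $\cO_\Delta$.
They are thus computed by the derived $t$-adic completion of the Hochschild complex of $V$.

Since $V\to\mathbb A^1$ is proper, each $HH^k(V)$ is a finitely generated $\bC[t]$-module.
Hence $HH^k(\cD)=HH^k(V)\otimes_{\bC[t]}R$.
It remains to note that $HH^{k}(V)=0$ for $k<0$ and $HH^0(V)=H^0(\cO_V)=\bC[t]$.
\end{proof}

\begin{proposition}\label{prop:deform}
There are $\beta\in tR$ and a cohomologically full and faithful $\bC[q]$-linear $A_\infty$-functor $\Psi_F\colon\cF_F\to\cD_\beta$ which reduces to $\Psi$ modulo $q$.
\end{proposition}

\begin{proof}
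Let $(\mathfrak C,\delta)$ be the Hochschild complex of $\cA$ with coefficients in $\cD$, viewed as a bimodule through $\Psi$.
By Proposition \ref{prop:block} and Morita invariance, its cohomology is $HH^*(\cD)$.

We look for a series
\[
 \Psi_F=\Psi+q\Psi_1+q^2\Psi_2+\cdots,\qquad \Psi_j\in\mathfrak C^{1-2j},
\]
which solves the $A_\infty$-functor equations from $\cF_F$ to $\cD[[q]]$ with curvature $-q\beta$.
The cochains $\Psi_j$ may have components of length zero.
If the equations hold modulo $q^j$, their coefficient of $q^j$ has the form $\delta\Psi_j=o_j$.
Here $o_j\in\mathfrak C^{2-2j}$ is a cocycle determined by $\beta$ and the earlier terms.

We have $o_1=\kappa\pm\beta$, where $\kappa$ comes from the terms linear in $q$ of the operations of $\cF_F$.
By Lemma \ref{lem:HH}, we can choose $\beta$ so that $o_1$ is exact.
For $j\geq2$, the cocycle $o_j$ has negative degree, so it is exact by the same lemma.
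Hence a solution exists.

The components of length zero of the solution make each $\Psi(L)$ into an object of $\cD_\beta$.
The other components form an $A_\infty$-functor to $\cD_\beta$.
On morphism complexes this functor is a quasi-isomorphism modulo $q$.
Both sides are $q$-adically complete in each degree, so it is a quasi-isomorphism.
Finally, $\beta$ is null-homotopic on the nonzero objects $\Psi(L)$, so it is not a unit.
\end{proof}

Let $m\geq1$ be the order of $\beta$ if $\beta\neq0$, and put $m=0$ if $\beta=0$.
We will show that $m=1$.

\begin{lemma}\label{lem:divisible}
If two branes $L,L'$ of $\cF_F$ become isomorphic after inverting $q$, then
\[
 [L']-[L]\in mH_2(U).
\]
\end{lemma}

\begin{proof}
Clearing denominators gives a morphism $L\to L'[2k]$ which becomes invertible after inverting $q$.
Let $P=(E,\eta)\in\cD_\beta$ be the cone of its image.
Then $[E]=[L']-[L]$ in $K_0(Y)$, and $q^N$ acts by zero on $P$ for some $N$.
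So $P$ is a direct summand of the cone of $q^N$ on $P$.
By Lemma \ref{lem:koszul}, it lies in the thick subcategory of $D(K_\beta)$ generated by $K_\beta\otimes E$.

Let $W$ be a vector bundle on $Y$ and put $M=R\Gamma(S,P\otimes W)$.
It follows that $M$ is a perfect module over the dg algebra $\Lambda=[R\xrightarrow{\beta}R]$.
Its cohomology is finite-dimensional, with Euler characteristic $\chi(E\otimes W)$.

If $\beta\neq0$, then $M$ is a finite complex of free modules over $R/(t^m)$, so $m$ divides $\chi(M)$.
If $\beta=0$, then $M'=M\otimes_\Lambda R$ is a perfect complex of $R$-modules with torsion cohomology.
The triangle $M'[1]\to M\to M'$ then gives $\chi(M)=0$.

In both cases $\chi(E\otimes W)\in m\bZ$ for all $W$.
The Euler form of $Y$ is unimodular, so $[E]\in mK_0(Y)$.
The claim follows because the subgroup \eqref{eq:lattice} is primitive.
\end{proof}

\subsection{Monodromy of the anticanonical pencil}

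\begin{lemma}\label{lem:monodromy}
Let $L\subset U$ be an oriented Lagrangian sphere.
There are oriented Lagrangian spheres $L_1,\dots,L_{12}\subset U$, each Hamiltonian isotopic to $L$ in $X$, with the following property.
If $n\geq0$ and $[L_k]-[L]\in nH_2(U)$ for all $k$, then $n=1$.
\end{lemma}

\begin{proof}
Exchange the roles of $D$ and $D'$, and choose a distinguished basis of thimbles $\Gamma_1,\dots,\Gamma_{12}\subset X\setminus D'$ with boundary on $D$.
Going once around the $k$-th vanishing path gives a loop $(D_s)_{0\leq s\leq1}$ of smooth members of the pencil, based at $D$.
An isotopy of closed symplectic submanifolds is induced by a symplectic isotopy of the ambient manifold \cite[Section 4]{Aur}.
As $H^1(X)=0$, we obtain a Hamiltonian isotopy $\phi_s$ with $\phi_0=\mathrm{id}$ and $\phi_s(D)=D_s$.
The map $\phi=\phi_1$ preserves $D$, and we put $L_k=\phi^{-1}(L)$.

For $x\in H_2(X,D)$, the class $\phi_*x-x$ is represented by the tube swept out by $\partial x$ during the isotopy.
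By the Picard--Lefschetz formula \cite[Section 6]{Lam}, this class is $\pm(\partial x\cdot\partial\Gamma_k)\,\Gamma_k$.
Using the intersection pairing between $H_2(U)$ and $H_2(X,D)$, we get
\[
 ([L_k]-[L])\cdot x=\pm(\partial x\cdot\partial\Gamma_k)\,([L]\cdot\Gamma_k).
\]
The map $\partial\colon H_2(X,D)\to H_1(D)$ is onto, and $\partial\Gamma_k$ is primitive.
So we can choose $x$ with $\partial x\cdot\partial\Gamma_k=1$.
The assumption therefore gives $[L]\cdot\Gamma_k\in n\bZ$ for all $k$.

Every class in $[D]^\perp\subset H_2(X)$ is represented by a cycle in $X\setminus D'$, so its image in $H_2(X,D)$ is a combination of the $\Gamma_k$.
Thus $[L]\cdot y\in n\bZ$ for all $y\in[D]^\perp$.
The lattice $[D]^\perp$ is unimodular, since $D^2=1$.
The class of $L$ in it has square $-2$, so it is primitive and pairs to $1$ with some $y$.
Hence $n=1$.
\end{proof}

\subsection{The mirror equivalence}

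\begin{theorem}\label{thm:main}
The functor $\Psi_F$ induces an equivalence $D^b\cF_F\cong D^b(F)$.
It satisfies $i_*\Psi_F(L)\cong\Psi(L)$ for every brane $L$ of $\cF_F$, and $\Psi_F(L_{G,a})\cong\cO_G(a)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:monodromy} to one of the spheres $L=L_{G,a}$.
The spheres $L_k$ are homologous to $L$ in $X$, so they underlie branes.
We grade them compatibly with their orientations.
By (F3), they become isomorphic to $L$ after inverting $q$.

The self-Floer cohomology of $L$ in $U$ is concentrated in even degrees.
So its self-Floer cohomology over $\bC[q]$ is free of rank two, and $L$ stays nonzero after inverting $q$.
Hence the $L_k$ are not orthogonal to $L$, and they belong to the block $\cF_F$.
Lemmas \ref{lem:divisible} and \ref{lem:monodromy} now give $m=1$.

Thus $K_\beta$ is a resolution of $\cO_F$.
Proposition \ref{prop:deform} and Lemma \ref{lem:koszul} give a fully faithful exact functor $\Psi_F\colon D^b\cF_F\to D^b(F)$ with $i_*\Psi_F(L)\cong\Psi(L)$.
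The object $\Psi_F(L_{G,a})$ pushes forward to the sheaf $\cO_G(a)$, so it is that sheaf.
By the filtration used in Proposition \ref{prop:block}, these sheaves generate $D^b(F)$ as a triangulated category.
Hence $\Psi_F$ is essentially surjective.
\end{proof}

Together with Corollary \ref{cor:extend} and Proposition \ref{prop:block}, this proves Theorem \ref{thm:A}.

\subsection{Half-spherical twists}

\begin{lemma}\label{lem:lift}
Let $M,M'\in D^b(F)$.
Suppose that $i_*M\cong i_*M'$, and that this object has no self-extensions of negative degree.
Then $M\cong M'$.
\end{lemma}

\begin{proof}
The normal bundle of $F$ is trivial, so there is a triangle $M[1]\to i^*i_*M\to M$.
It gives exact sequences
\[
 \Ext_F^{k-2}(M,M')\to\Ext_F^k(M,M')\to\Ext_Y^k(i_*M,i_*M')\to\Ext_F^{k-1}(M,M').
\]
The groups $\Ext_F^k(M,M')$ vanish for $k\ll0$, and hence for all $k<0$ by induction.
So the isomorphism $i_*M\to i_*M'$ lifts to a morphism $M\to M'$.
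The lift is an isomorphism on cohomology sheaves.
\end{proof}

\begin{theorem}\label{thm:twist}
For every brane $L$ of $\cF_F$, the brane $\tau_{G,a}L$ lies in $\cF_F$, and
\[
 \Psi_F(\tau_{G,a}L)\cong H_{\cO_G(a)}(\Psi_F(L)).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:seidel}(4), we have $\Psi(\tau_{G,a}L)\cong T_{\cO_G(a)}\Psi(L)$, which is supported on $F$.
By Theorem \ref{thm:main} and \eqref{eq:half}, both sides of the asserted isomorphism push forward to this object.
Its self-extensions are $H^*(L;\bC)$, so Lemma \ref{lem:lift} applies.
\end{proof}

\section{Applications to the remaining Kodaira fibers}\label{sec:others}

\subsection{The cuspidal cubic}
Let $F=G_0+G_1$ be of type $\III$, where $G_0$ meets the section.
The map from $Y$ to its Weierstrass model restricts to a contraction $c\colon F\to\overline F$ of $G_1$.
The curve $\overline F$ is the cuspidal cubic, and $c_*\cO_F\cong\cO_{\overline F}$ by base change.

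\begin{proposition}\label{prop:cusp}
There is an equivalence $D^b(\overline F)\cong D^b\cF_F/\langle L_{G_1,-1}\rangle$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to show that $c_*$ is the quotient by $\cO_{G_1}(-1)$.
We recall the standard argument; compare \cite{BB}.
The fibers of $c$ have dimension at most one.
So for a bounded above complex $M$ there are exact sequences
\[
 0\to R^1c_*\cH^{k-1}(M)\to\cH^k(c_*M)\to R^0c_*\cH^k(M)\to0 .
\]
Hence $c_*$ kills $M$ if and only if it kills every cohomology sheaf of $M$.
As on the resolution of any $A_1$-singularity, the sheaves killed by $c_*$ are the direct sums of copies of $\cO_{G_1}(-1)$.

For $N\in D^b(\overline F)$ we have $c_*c^*N\cong N$, so all but finitely many cohomology sheaves of $c^*N$ are killed by $c_*$.
The truncations $\tau_{\geq-k}c^*N$ with $k\gg0$ are therefore canonically isomorphic in the quotient category.
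The unit and counit of adjunction show that they define a quasi-inverse to $c_*$.
\end{proof}

Taking the quotient by a Lagrangian sphere is the analogue of the definition of the Fukaya category of a nodal variety studied in \cite{Jef}.

\subsection{Quotients of a torus}
Let $\bT=\mathbb R^2/\bZ^2$.
Let $\Gamma=\langle\gamma\rangle$ be a cyclic group of order $m\geq2$ acting on $\bT$ in one of the following ways:
\begin{enumerate}
\item[(a)] $m=2$ and $\gamma(x,y)=(-x,-y)$;
\item[(b)] $\gamma(x,y)=(x+1/m,y)$.
\end{enumerate}
Fix $n\geq1$ and put $N=mn$.
The points $z_k=((2k-1)/2N,\,1/2)$, for $k\in\bZ/N$, are permuted freely by $\Gamma$.
The Fukaya category of $\bT$ relative to these points is defined over the power series ring in variables $t_{z_k}$ of degree zero \cite{LPo}.

Let $\gamma$ act on $\bC[[s]]$ by $s\mapsto\zeta s$, where $\zeta$ is a primitive $m$-th root of unity.
Choose a point $z$ in each orbit of marked points, and specialize $t_{\gamma^jz}=\zeta^js$.
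The group $\Gamma$ preserves the horizontal line field, and we may take the Liouville form to be invariant.
So $\Gamma$ acts semilinearly on the resulting category over $\bC[[s]]$.
To make the action strict, one takes $m$ copies of each object and chooses equivariant perturbation data.

We write $\cF(\bT/\Gamma,n)$ for the crossed product by this action.
It is linear over $R=\bC[[t]]$, where $t=s^m$.
Its reduction modulo $t$ counts only polygons which cover the marked points fewer than $m$ times in total.

\begin{theorem}\label{thm:torus}
There is an equivalence
\[
 D^\pi\bigl(\cF(\bT/\Gamma,n)\otimes_RR/(t)\bigr)\cong\Perf(F),
\]
where $F$ is a Kodaira fiber of type $\I_n^*$ in case \textup{(a)} and of type ${}_m\I_n$ in case \textup{(b)}.
\end{theorem}

\begin{proof}
By \cite[Theorem A]{LPo}, which is proved at the $A_\infty$-level, the split-closed derived relative Fukaya category is the category of perfect complexes on the $N$-Tate curve.
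The circle $\{y=0\}$ corresponds to the structure sheaf.
The circle $\{x=k/N\}$ corresponds to a section $\sigma_k$ through the $k$-th component of the central fiber.
The variables are the smoothing parameters of the nodes.
Our specialization therefore gives a regular surface $\cE$ over $\bC[[s]]$ with central fiber of type $\I_N$.

We first show that the action of $\Gamma$ on $\Perf(\cE)$ is geometric.
Let $\Phi$ be the autoequivalence given by $\gamma$.
It fixes $\cO_\cE$ and permutes the $\cO_{\sigma_k}$.
The twist along $\cO_{\sigma_k}$ relative to $\bC[[s]]$ is tensoring with $\cO(\sigma_k)$.
So $\Phi$ commutes with tensoring with the ample bundle $\cL=\cO(\sum_k\sigma_k)$.
It thus induces an automorphism of the section ring of $\cL$, and hence a semilinear automorphism $g$ of $\cE$.

The functor $g^*\circ\Phi$ is $\bC[[s]]$-linear, and agrees with the identity on the powers of $\cL$ and the morphisms between them.
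By Serre's description of sheaves as graded modules, its kernel is the diagonal.
So $\Phi\cong g_*$, and $g^m=\mathrm{id}$.
The $R$-linear coherent actions with this generator form a torsor under $H^2(\Gamma,\bC[[s]]^\times)$.
This group vanishes, because $\bC[[s]]^\times$ is the product of the trivial module $\bC^*$ and a uniquely divisible module.
We obtain an $R$-linear equivalence
\[
 D^\pi\cF(\bT/\Gamma,n)\cong\Perf([\cE/\Gamma]).
\]

Next, $\Gamma$ acts freely on the nodes of the central fiber.
For $N\geq3$ this is clear from its action on the components.
Suppose that $N=2$ and that the involution $g$ fixes a node.
In case (a), it fixes three points on each component, so it is trivial on the tangent space at the node.
In case (b), it exchanges the two branches.
In both cases it fixes the quadratic term of $s$ at the node, which contradicts $g^*s=-s$.

In case (b), the action on $\cE$ is therefore free, and the central fiber of $S=\cE/\Gamma$ is of type ${}_m\I_n$.
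In case (a), the involution reflects the cycle and has two fixed points on each of the two invariant components.
So $\cE/\Gamma$ has four $A_1$-singularities.
The central fiber of its minimal resolution $S$ is a chain of $n+1$ double curves with two reduced curves attached at each end, which is of type $\I_n^*$.

In both cases there is an $R$-linear equivalence $\Perf([\cE/\Gamma])\cong\Perf(S)$, given in case (a) by the McKay correspondence \cite{BKR}.
Base change to $R/(t)$ proves the theorem.
\end{proof}

\subsection{Scheme structures}
It remains to see which individual fibers are covered.
The reduced curves of types $\II$, $\III$ and $\IV$ are unique up to isomorphism.
The same holds for $\I_n^*$ with $n\geq1$.
Indeed, one can choose the formal coordinate so that $j=t^{-n}$, and the generic fiber is then the unique nontrivial quadratic twist of a fixed Tate curve.
The other additive types are handled by the following.

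\begin{proposition}\label{prop:coverage}
Let $F$ be a fiber of type $\I_0^*$, $\IV^*$, $\III^*$ or $\II^*$ of an arbitrary elliptic surface.
For type $\II^*$, assume that the $j$-invariant vanishes to order exactly two.
Then $D^b(F)\cong D^b(F')$ for a fiber $F'$ of the same type to which Theorem \ref{thm:A} applies.
\end{proposition}

\begin{proof}
Take a minimal equation $y^2=x^3+f(t)x+g(t)$ over $R$, and write $f_k,g_k$ for the coefficients.
Put $m=2,3,4,6$ in the four cases, and $t=s^m$.
The equation
\[
 y^2=x^3+s^{-4(m-1)}f(s^m)\,x+s^{-6(m-1)}g(s^m)
\]
defines a smooth family $\cE$ over $\bC[[s]]$.
The natural action of $\mu_m$ preserves the form $y^{-1}dx\wedge ds$, and the minimal resolution of the quotient is the original surface over $R$.
The McKay equivalence \cite{BKR} is $R$-linear, so it restricts to the fibers over $t=0$.
Hence $D^b(F)$ depends only on this equation modulo $s^m$.
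That is, it depends only on
\[
 (f_2,g_3),\qquad(f_3,g_4),\qquad(f_3,g_5),\qquad(f_4,g_5)
\]
in the four cases.

We may therefore change the higher coefficients.
We arrange that $\deg f=4$ and $\deg g=6$, with $f_4=-3c^2$ and $g_6=2c^3$ for some $c\neq0$.
For type $\II^*$ this is possible because the assumption on $j$ means $f_4\neq0$.
Then $4f^3+27g^2$ has degree at most $11$, and its coefficient of $t^{11}$ is $108c^3(cf_3+g_5)$.

This coefficient can be made nonzero.
In the first two cases $g_5$ is free.
In the third, $f_3\neq0$ and $c$ is free.
In the fourth, $f_3=0$ and $g_5\neq0$.
The resulting rational elliptic surface has a fiber of type $\I_1$ at infinity, and we take $F'$ to be its fiber at $t=0$.
\end{proof}

\end{document}
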